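\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Oo}{\mathcal O}
\newcommand{\de}{\partial}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title[Bounded realizations and embeddings]{Bounded realizations of pseudoconvex models and embeddings of Stein manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a pseudoconvex weighted homogeneous polynomial model is biholomorphic to a bounded domain if and only if it contains no nonconstant entire curve. This gives bounded realizations of the Kohn--Nirenberg domain and of all h-extendible models. The proof rests on an embedding theorem: a Stein manifold which immerses holomorphically in $\C^N$, $N\geq3$, with positive codimension also admits an injective holomorphic immersion in $\C^N$.
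\end{abstract}

\maketitle

\section{Introduction}

An unbounded domain in $\C^N$ can resemble a bounded one in many ways. The strongest is to be biholomorphic to a bounded domain, and one of the weakest is to contain no nonconstant entire curve. Extending a theorem of Barth \cite{Ba}, Bracci and Saracco \cite{BS} showed that for convex domains these two properties, and many others, are equivalent (see \cite{NS} for $\C$-convex domains). Their bounded realization is built from $N$ independent supporting hyperplanes.

The models obtained by scaling at boundary points of finite type need not have any supporting complex hypersurface. The first example, by Kohn and Nirenberg \cite{KN}, is
\begin{equation}\label{KN}
\Re w+|zw|^2+|z|^8+\tfrac{15}{7}|z|^2\Re z^6<0 .
\end{equation}
Peak functions on such models were constructed by Bedford and Forn\ae ss \cite{BF} in $\C^2$, and by Diederich and Herbort \cite{DH} and Yu \cite{Yu} in the h-extendible case. Tautness and completeness of invariant metrics were studied in \cite{Ga} and \cite{AGK}. These methods give $N+1$ bounded functions which separate points. Whether $N$ functions suffice has been asked already for the domain \eqref{KN}; see \cite{AGK}, \cite{FK}.

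We answer this question in every dimension. Fix positive integers $m_1,\dots,m_{N-1},m$, and write $t\cdot z=(t^{m_1}z_1,\dots,t^{m_{N-1}}z_{N-1})$ for $t\in\C$. A function $P$ is \emph{homogeneous} if $P(t\cdot z)=t^mP(z)$ for $t>0$. A \emph{model} is a domain
\[
D=\{(z,w)\in\C^{N-1}\times\C:\ \Re w+P(z)<0\},
\]
where $N\geq2$ and $P$ is a homogeneous plurisubharmonic polynomial.

\begin{theorem}\label{main}
For a model $D\subset\C^N$ the following conditions are equivalent:
\begin{enumerate}
\item there is a biholomorphism of $D$ onto a bounded domain of $\C^N$;
\item $D$ is Kobayashi hyperbolic;
\item $D$ is taut;
\item $D$ is complete Kobayashi hyperbolic;
\item every holomorphic map $\C\to D$ is constant;
\item there is no $z\neq0$ for which $t\mapsto P(t\cdot z)$ is harmonic on $\C$;
\item $\de D$ has finite D'Angelo type at every point;
\item there are peak and antipeak functions for $D$ at infinity;
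\item the Bergman metric of $D$ exists and is complete.
\end{enumerate}
\end{theorem}

The new implication is (7)$\Rightarrow$(1); the others are known or follow quickly from known results. As in \cite{BF}, we pass to the space $S$ of complex leaves of the dilation flow, and we realize $D$ as a relatively compact domain in $S\times\C$. For $N=2$ the uniformization theorem then finishes the proof (compare the normal form of Miebach and Oeljeklaus \cite{MO}). For $N\geq3$, however, $S$ is an abstract Stein manifold of dimension $N-1$, and we have to embed it in $\C^N$ as a hypersurface.

This is far below the range of the known embedding theorems. By Eliashberg and Gromov \cite{EG} and Sch\"urmann \cite{Sc}, a Stein manifold of dimension $n\geq2$ embeds properly in $\C^{[3n/2]+1}$. In lower dimensions there is a homotopy principle for immersions \cite{Gr}, but the double points of an immersed hypersurface form a divisor which no small perturbation removes. Our second result says that they can nevertheless be avoided.

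\begin{theorem}\label{emb}
Let $X$ be a Stein manifold of dimension $n$, and let $N>n$, $N\geq3$. Then $X$ admits an injective holomorphic immersion in $\C^N$ if and only if there is a continuous injective complex vector bundle map $TX\to X\times\C^N$.
\end{theorem}

Thus for $n\geq 2$ every Stein $n$-manifold has an injective holomorphic immersion in $\C^{[3n/2]}$, which is optimal, and every parallelizable one has such an immersion in $\C^{n+1}$. The maps in Theorem \ref{emb} need not be proper, and by examples of Forster \cite{Fs} they cannot always be.

The proof follows the scheme of convex bumps and handles used by Forstneri\v c \cite{F3} for submersions. Two new ingredients preserve injectivity. First, in positive codimension every embedding of a holomorphically convex compact set can be perturbed so that its image is polynomially convex (Proposition \ref{hull}). Second, a bump can be moved off the part already embedded by an automorphism which preserves one coordinate (Lemma \ref{push}). The device of shrinking and then moving a convex set is standard in Anders\'en--Lempert theory \cite{FR}; versions with holomorphic parameters appear in \cite{Ks} and \cite{FW}.

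\section{Preliminaries}

Throughout, $X$ is a connected Stein manifold of dimension $n$. An \emph{embedding of a compact set} $V\subset X$ is a holomorphic map from a neighborhood of $V$ to $\C^N$ which is injective on $V$ and has injective differential at the points of $V$. It is then an injective immersion near $V$. This property is stable under holomorphic perturbations which are small on a neighborhood of $V$.

We write $\widehat K$ for the polynomial hull of $K$. We use the Oka--Weil theorem and the following facts about compact sets (see \cite{F4}; for (H4) see \cite[Lemma 6.5]{F2}, and for (H5) see \cite{F1}). The first three also hold for $\Oo(X)$-convexity.
\begin{enumerate}
\item[(H1)] A polynomially convex set has a basis of polynomially convex neighborhoods. Hence, if $\widehat K$ lies in an open set, so does the hull of every compact set in a small neighborhood of $K$.
\item[(H2)] If $K_1\cap K_2=\emptyset$ and $K_1\cup K_2$ is polynomially convex, then so are $K_1$, $K_2$, and $L_1\cup L_2$ for all polynomially convex $L_i\subset K_i$.
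\item[(H3)] If $K$ is polynomially convex and $u$ is continuous and plurisubharmonic near $K$, then $K\cap\{u\leq0\}$ is polynomially convex.
\item[(H4)] If $K,L$ are polynomially convex and $K\cap\Gamma\subset L\subset\Gamma$ for a closed complex subvariety $\Gamma$, then $K\cup L$ is polynomially convex.
\item[(H5)] If $K\subset\C^k$ is polynomially convex and $k\geq2$, then $\C^k\setminus K$ is $(k-1)$-connected.
\end{enumerate}

A map between subsets of $\C^N$ is called \emph{fibered} if it preserves the first coordinate.

\begin{theorem}[Anders\'en--Lempert, Forstneri\v c--Rosay, Kutzschebauch]\label{AL}
Let $N\geq3$.
\begin{enumerate}
\item A biholomorphism of a convex domain of $\C^N$ onto a Runge domain is a locally uniform limit of automorphisms of $\C^N$ \cite{AL}.
\item Let $\phi_t$, $0\leq t\leq1$, be a smooth isotopy of fibered injective holomorphic maps near a compact set $L\subset\C^N$, with $\phi_0=\id$ and all $\phi_t(L)$ polynomially convex. Then $\phi_1$ is a uniform limit near $L$ of fibered automorphisms of $\C^N$ \cite{FR}, \cite{Ku}.
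\end{enumerate}
\end{theorem}

\begin{theorem}[Forstneri\v c {\cite[Theorem 4.1]{F3}}]\label{split}
Let $A,B$ be compact sets in a complex manifold. Assume that $A\cup B$ has a basis of Stein neighborhoods and that $\overline{A\setminus B}\cap\overline{B\setminus A}=\emptyset$. Fix an open set $U\supset A\cap B$. If $\gamma$ is injective, holomorphic and close enough to the identity on $U$, there are injective holomorphic maps $\alpha,\beta$ on fixed neighborhoods of $A,B$ with $\gamma\circ\alpha=\beta$ near $A\cap B$. They tend to the identity as $\gamma$ does.
\end{theorem}

A map is \emph{almost proper} if the connected components of the preimage of each compact set are compact.

\begin{theorem}[Bishop \cite{Bi}; see {\cite[VII.C]{GR}}]\label{bishop}
Almost proper holomorphic maps $X\to\C^n$ are dense in $\Oo(X)^n$.
\end{theorem}

Models of finite type are called \emph{h-extendible} because of the next result. The references assume that $P$ has no pluriharmonic terms, but such terms can be absorbed in $w$.

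\begin{theorem}[Diederich--Herbort \cite{DH}, Yu \cite{Yu}]\label{bump}
If the model $D$ is of finite type, there is a homogeneous function $b$, positive and of class $C^1$ outside the origin, such that $P-b$ is plurisubharmonic on $\C^{N-1}$.
\end{theorem}

Finally, let $\varphi:\overline D\to\R$ be continuous, and plurisubharmonic in $D$. Following \cite{Ga}, we call $\varphi$ a \emph{peak function at infinity} if it is negative and tends to $0$ at infinity, and an \emph{antipeak function at infinity} if it tends to $-\infty$ there.

\section{The proof of Theorem \ref{emb}}

We begin with the step which uses positive codimension.

\begin{proposition}\label{hull}
Let $N>n$ and let $V\subset X$ be compact and $\Oo(X)$-convex. Every embedding $F$ of $V$ in $\C^N$ can be approximated, uniformly near $V$, by embeddings $F'$ such that $F'(L)$ is polynomially convex for every $\Oo(X)$-convex compact set $L\subset V$.
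\end{proposition}

\begin{proof}
Fix an $\Oo(X)$-convex compact neighborhood $V_1$ of $V$ which is embedded by $F$. By the Oka--Weil theorem and Theorem \ref{bishop}, we may assume that $F$ is holomorphic on $X$ and that its first $n$ components form an almost proper map $h$. We keep $h$ fixed and put $F_\varphi=(h,\varphi)$ for $\varphi\in\Oo(X)^{N-n}$.

Call a compact set $M\subset X$ \emph{good} if for all $\varphi$ and $\eps>0$ there is $\varphi'\in\Oo(X)^{N-n}$ such that $|\varphi'-\varphi|<\eps$ on $M$ and the hull of $F_{\varphi'}(M)$ lies in the $\eps$-neighborhood of $F_\varphi(M)$. We first show that $V_1$ is good.

\emph{Step 1: a large good set.} Take a closed ball $Q\supset h(V_1)$ and an open ball $Q'\supset Q$. Let $X'$ be the union of the finitely many components of $h^{-1}(Q')$ which meet $V_1$. Then $h:X'\to Q'$ is proper, so its fibers have at most $d$ points for some $d$. Each $F_\varphi(X')$ is a closed subvariety of $Q'\times\C^{N-n}$. Hence the compact set $X_0=X'\cap h^{-1}(Q)$ has polynomially convex image under every $F_\varphi$, and it is good.

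\emph{Step 2: if $M\subset X_0$ is good and $f\in\Oo(X)$, then $M'=M\cap\{|f|\leq1\}$ is good.} Given $\varphi$ and $\eps$, let $W$ be the open $\eps$-neighborhood of $F_\varphi(M')$ and let $\mathbb B$ be a closed ball containing $W$. Choose $c>1$ so that $F_\varphi(M\cap\{|f|\leq c\})$ is within $\eps/2$ of $F_\varphi(M')$. In $(1,c)$ choose disjoint closed intervals $J_0,\dots,J_d$ of positive length, in decreasing order, with midpoints $r_i$.

Since the fibers of $h$ in $X'$ have at most $d$ points, the $d+1$ compact sets $h(M\cap\{|f|\in J_i\})$ have no common point. Choose open neighborhoods $U_i$ of them with no common point, and put
\[
W_i=W\cup(U_i\times\C^{N-n})\cup(\C^N\setminus\mathbb B).
\]
Starting from $\varphi_{-1}=\varphi$, we construct $\varphi_0,\dots,\varphi_d$ such that
\begin{equation}\label{ind}
|\varphi_i-\varphi|<\frac\eps2\ \text{ on } M\cap\{|f|\leq\min J_i\},\qquad
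\widehat{F_{\varphi_i}(M')}\subset\bigcap_{l\leq i}W_l .
\end{equation}
Given $\varphi_{i-1}$, let $\psi=\varphi_{i-1}+((f/r_i)^j,0,\dots,0)$ with $j$ large. For $x\in M$, the point $F_\psi(x)$ lies in $W$ if $|f(x)|\leq\min J_i$. It lies in $U_i\times\C^{N-n}$ if $|f(x)|\in J_i$, and outside $\mathbb B$ if $|f(x)|\geq\max J_i$. Thus $F_\psi(M)\subset W_i$. As $M$ is good, there is $\varphi_i$ arbitrarily close to $\psi$ on $M$ such that the hull of $F_{\varphi_i}(M)$ lies in $W_i$. On $M\cap\{|f|\leq\min J_i\}$, which contains $M'$, the map $\varphi_i$ can be taken arbitrarily close to $\varphi_{i-1}$. By (H1) the earlier inclusions persist, and \eqref{ind} follows.

The hull of $F_{\varphi_d}(M')$ lies in $\mathbb B\cap W_0\cap\dots\cap W_d=W$. So $M'$ is good.

\emph{Step 3: conclusion.} Every neighborhood of $V_1$ contains a set of the form $X_0\cap\{|f_1|\leq1,\dots,|f_k|\leq1\}$ which contains $V_1$. These sets are good, and therefore $V_1$ is good.

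Let $r$ be a holomorphic left inverse of $F$ on a tubular neighborhood $T$ of $F(V_1)$. Take $F'$ very close to $F$ on $V_1$ such that the hull of $F'(V_1)$ lies in $T$, and let $E=F'(V)$. By the Oka--Weil theorem, $r(\widehat E)$ lies in the $\Oo(X)$-hull of $r(E)$. By (H1), it therefore lies in a small neighborhood of $V$, on which $r\circ F'$ has a holomorphic inverse. So $r'=(r\circ F')^{-1}\circ r$ is holomorphic near $\widehat E$ and $r'\circ F'=\id$ on $V$.

The map $F'\circ r'-\id$ vanishes on $E$, hence on $\widehat E$. If $L\subset V$ is $\Oo(X)$-convex and $z\in\widehat{F'(L)}$, the Oka--Weil theorem gives $r'(z)\in L$. Thus $z=F'(r'(z))\in F'(L)$.
\end{proof}

The next step uses $N\geq3$. We write points of $\C^N$ as $(z_1,z')$.

\begin{lemma}\label{push}
Let $N\geq3$ and $\eta\in\R$. Let $K\subset\{\Re z_1\geq\eta\}$ and $\Sigma\subset\{\Re z_1\leq\eta\}$ be disjoint compact sets in $\C^N$ with polynomially convex union. Assume that $\Sigma$ is convex and contains the graph of a polynomial map $s$ over $\Delta=z_1(\Sigma)$. Then for every compact set $B\subset\C^N$ there are fibered automorphisms $G$, arbitrarily close to the identity on $\Sigma$, such that $G(B)\cap K=\emptyset$.
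\end{lemma}

\begin{proof}
Choose $q\in\C^{N-1}$ such that $\C\times\{q\}$ misses $K$. We first find polynomial maps $s_t$, depending smoothly on $t\in[0,1]$, with $s_0=s$ and $s_1=q$, whose graphs $\Gamma_t$ over $\Delta$ miss $K$. This is a condition only over the segment $J=\Delta\cap\{\Re z_1=\eta\}$.

By (H5), the fibers of $\C^N\setminus K$ over $J$ are connected and simply connected. A path from $s(x)$ to $q$ in the fiber over $x\in J$ gives a homotopy of continuous sections near $x$. Subdivide $J$ into intervals over which such homotopies exist. At a division point the two resulting paths are homotopic in the fiber, with fixed endpoints. Since $K$ is closed, this lets us modify one of the two homotopies near that point so that they match. We obtain a homotopy over $J$. Approximating it by a polynomial in $(z_1,t)$ and correcting the endpoints linearly in $t$ gives $s_t$.

Let $Z_t=\{x\in\C:(x,s_t(x))\in K\}$. The sets $Z_t$ and $\Delta$ are disjoint polynomially convex subsets of the plane, so their union is polynomially convex. By (H4), $K\cup\Gamma_t$ is polynomially convex. Consider the fibered automorphisms
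\[
e_{t,\tau}(z_1,z')=\bigl(z_1,\ s_t(z_1)+\tau(z'-s(z_1))\bigr),\qquad 0<\tau\leq1 .
\]
Every $e_{t,\tau}(\Sigma)$ is polynomially convex. Since $e_{0,\tau}(\Sigma)\subset\Sigma$, the sets $K\cup e_{0,\tau}(\Sigma)$ are polynomially convex by (H2). As $\tau\to0$, the set $e_{t,\tau}(\Sigma)$ shrinks to $\Gamma_t$. By (H1), (H2) and compactness of $[0,1]$, for small $\tau_0$ all the sets $e_{t,\tau_0}(\Sigma)$ miss $K$ and have polynomially convex union with $K$. We may also assume that $e=e_{1,\tau_0}$ maps $B$ off $K$.

Take the isotopy which is the identity near $K$, and which near $\Sigma$ follows first $e_{0,\tau}$, $1\geq\tau\geq\tau_0$, and then $e_{t,\tau_0}$, $0\leq t\leq1$. Theorem \ref{AL}(2) gives a fibered automorphism $\Phi$ close to the identity on $K$ and close to $e$ near $\Sigma$. Then $G=\Phi^{-1}\circ e$ is close to the identity on $\Sigma$, and $G(B)\cap K=\emptyset$ because $e(B)\cap\Phi(K)=\emptyset$.
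\end{proof}

\begin{proposition}\label{ext}
Let $N>n$, $N\geq3$. Let $A$, $B$ and $A\cup B$ be $\Oo(X)$-convex compact sets. Assume that $B$ and $A\cap B\neq\emptyset$ are convex in some holomorphic coordinates near $B$. Then every embedding $F$ of $A$ in $\C^N$ is a uniform limit on $A$ of embeddings of $A\cup B$.
\end{proposition}

\begin{proof}
\emph{Step 1: reduction to a half-space.} Choose real affine functions $\lambda_1,\dots,\lambda_k$, negative on $A\cap B$, such that $F$ embeds $A\cup B_0$, where $B_j=B\cap\{\lambda_i\leq0\text{ for } i>j\}$. The function equal to $0$ near $A$ and to $\max(0,\lambda_{j+1},\dots,\lambda_k)$ near $B$ is plurisubharmonic near $A\cup B$. So $A\cup B_j$, like $B_j$, is $\Oo(X)$-convex by (H3). It suffices to pass from $A\cup B_{j-1}$ to $A\cup B_j$. After an affine change of coordinates we may thus assume that
\[
A\cap B\subset\{\Re z_1<0\},\qquad F\text{ embeds }A\cup B^-,\quad B^-=B\cap\{\Re z_1\leq0\}.
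\]
Let $\Sigma_0=B\cap\{\Re z_1=0\}$. If it is empty, there is nothing to prove.

The set $A\cup\Sigma_0$ is $\Oo(X)$-convex. Indeed, let $\Delta_0\subset\{\Re z_1<0\}$ be a compact convex neighborhood of $z_1(A\cap B)$. There is a continuous subharmonic function $u\geq0$ on $\C$ with zero set $\Delta_0\cup z_1(\Sigma_0)$. Apply (H3) to the function equal to $0$ near $A$ and to $u(z_1)$ near $B$, and then use (H2). By Proposition \ref{hull} we may now assume that $F(B^-)$ and $F(A\cup\Sigma_0)$ are polynomially convex.

\emph{Step 2: thickening.} The normal bundle of $F$ is holomorphically trivial near the convex set $B^-$. It therefore extends to a bundle over a Stein neighborhood of $A\cup B$ which is trivial near $B$. Let $Y$ be its total space. We regard $A\cup B$ as a subset of the zero section, and identify a neighborhood of $B$ in $Y$ with an open subset of $\C^N$. The map $F$ extends to an injective holomorphic map on a neighborhood $\mathcal U$ of $A\cup B^-$ in $Y$.

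We fix the following sets, in this order.
\begin{enumerate}
\item[(a)] A convex open neighborhood $U\subset\mathcal U$ of $B^-$ such that $F(U)$ is Runge. Any small convex neighborhood will do, since $F(B^-)$ has a basis of Runge neighborhoods.
\item[(b)] Disjoint compact neighborhoods $\widetilde A\subset\mathcal U$ of $A$ and $\widetilde\Sigma\subset U$ of $\Sigma_0$ such that $F(\widetilde A\cup\widetilde\Sigma)$ is polynomially convex.
\item[(c)] A compact convex neighborhood $\Sigma_1\subset\operatorname{int}\widetilde\Sigma$ of $\Sigma_0$. As $\Sigma_0$ is convex, it contains the graph of a complex affine map $s$ over the segment $z_1(\Sigma_0)$. Let $I\subset\R$ be a compact interval, with $\Im z_1(\Sigma_0)$ in its interior, such that the graph of $s$ over $iI$ lies in $\operatorname{int}\Sigma_1$.
\item[(d)] A number $\eta>0$ and a compact neighborhood $\widetilde B$ of $B$, both so small that $\Sigma=\Sigma_1\cap\{|\Re z_1|\leq\eta,\ \Im z_1\in I\}$ contains $\widetilde B\cap\{|\Re z_1|\leq\eta\}$ and the graph of $s$ over $[-\eta,\eta]+iI$.
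\end{enumerate}
The sets
\[
A'=A\cup\bigl(B\cap\{\Re z_1\leq\eta/2\}\bigr)\subset\mathcal U,\qquad B'=B\cap\{\Re z_1\geq0\}
\]
satisfy the hypotheses of Theorem \ref{split} in $Y$, and $A'\cap B'\subset\operatorname{int}\Sigma$.

\emph{Step 3: gluing.} By Theorem \ref{AL}(1) there is an automorphism $H$ such that $F_1=H^{-1}\circ F$ is as close as we wish to the identity on a fixed neighborhood of $B^-\cup\widetilde\Sigma$. Then $F_1(\widetilde\Sigma)$ is a neighborhood of $\Sigma$. By (b), (H2) and (H3), Lemma \ref{push} applies to $\Sigma$ and
\[
K=F_1(\widetilde A)\cap\{\Re z_1\geq\eta\}.
\]
We get a fibered automorphism $G$, as close as we wish to the identity on $\Sigma$, with $G(\widetilde B)\cap K=\emptyset$ and $G(\Sigma)\subset F_1(\widetilde\Sigma)$. It follows that
\begin{equation}\label{miss}
G\bigl(\widetilde B\cap\{\Re z_1\geq0\}\bigr)\cap F_1(\widetilde A)=\emptyset .
\end{equation}
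For points with $\Re z_1\geq\eta$ this holds because $G$ is fibered, and the remaining points lie in $\Sigma$.

The map $\gamma=G^{-1}\circ F_1$ is close to the identity on a fixed neighborhood of $A'\cap B'$. With $\alpha,\beta$ from Theorem \ref{split}, define
\[
F_2=F_1\circ\alpha\ \text{ near }A',\qquad F_2=G\circ\beta\ \text{ near }B'.
\]
This is a local biholomorphism near $A\cup B$, injective on $A'$ and on $B'$.

Let $x\in A'\setminus B'$ and $y\in B'\setminus A'$. Then $\beta(y)\in\widetilde B\cap\{\Re z_1>\eta/4\}$. If $x\in A$, then $\alpha(x)\in\widetilde A$, so $F_2(x)\neq F_2(y)$ by \eqref{miss}. Otherwise $x\in B^-$, and $\Re z_1$ is less than $\eta/4$ at $F_2(x)$ and greater than $\eta/4$ at $F_2(y)$. So $F_2$ is injective on $A\cup B$. The restriction of $H\circ F_2$ to the zero section is an embedding of $A\cup B$. On $A$ it equals $F\circ\alpha$, which is as close to $F$ as we wish.
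\end{proof}

\begin{proof}[Proof of Theorem \ref{emb}]
The condition is clearly necessary. Conversely, let $\Theta:TX\to X\times\C^N$ be an injective complex bundle map. Call an embedding of a compact set \emph{compatible} if, near that set, its differential is homotopic to $\Theta$ through such maps.

\emph{Noncritical levels.} Let $\tau$ be a smooth strongly plurisubharmonic exhaustion of $X$ without critical values in $[c,c']$. We claim that a compatible embedding of $\{\tau\leq c\}$ is a uniform limit of compatible embeddings of $\{\tau\leq c'\}$. Near each regular point, $\tau$ is strongly convex in suitable holomorphic coordinates. Cover a given level set by finitely many small $\Oo(X)$-convex balls in such coordinates, and let $\chi_i$ be a subordinate partition of unity near it. By subdividing $[c,c']$ we may assume that $c,c'$ are very close to that level. The sets
\[
A_j=\{\tau-(c'-c)(\chi_1+\dots+\chi_j)\leq c\}
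\]
are then $\Oo(X)$-convex and increase from $\{\tau\leq c\}$ to $\{\tau\leq c'\}$. Proposition \ref{ext} applies to $A_{j-1}$ and the intersection of $A_j$ with the $j$-th closed ball. Compatibility is preserved, since $\{\tau\leq c'\}$ deformation retracts onto a sublevel set in the interior of $\{\tau\leq c\}$.

\emph{Critical levels.} We use the description in \cite[Section 6]{F3}. Let $\rho$ be a strongly plurisubharmonic Morse exhaustion with one critical point on each critical level, in quadratic normal form near these points. At a critical point of index $0$ a small ball appears. We embed it far from the image of the other components, which grow as above.

Let $p$ be a critical point of index $k$, $1\leq k\leq n$. By \cite[Lemma 6.7]{F3} there are regular values $c_0<c<\rho(p)<c_1$ close to $\rho(p)$ with the following properties. A totally real $k$-disc $E$ is attached transversally to $A=\{\rho\leq c\}$ along $\de E$, the set $A\cup E$ is $\Oo(X)$-convex, and some strongly plurisubharmonic exhaustion $\tau$ without critical values in $(0,1]$ satisfies
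\[
\{\rho\leq c_0\}\subset\{\tau\leq0\}\subset A\cup E,\qquad \{\rho\leq c_1\}\subset\{\tau\leq1\}.
\]
By the noncritical case it is enough to approximate a compatible embedding $F$ of $A$ by compatible embeddings of $A\cup E$.

We may assume that $\Theta=dF$ near $A$ and, by Proposition \ref{hull}, that $F(A)$ is polynomially convex. By (H5) there is a smooth map $f:E\to\C^N$, equal to $F$ near $\de E$, such that $f(E\setminus\de E)$ misses $F(A)$. We apply Gromov's homotopy principle for totally real immersions, in its relative and $C^0$-dense form \cite[Section 2.4]{Gr}. It makes $f$ a totally real immersion with $df$ homotopic to $\Theta|_{TE}$ through totally real injections, relative to a neighborhood of $\de E$. Since $2k<2N$, a small perturbation makes $f$ injective. The two changes are uniformly small and take place away from $\de E$, so $f(E\setminus\de E)$ still misses $F(A)$.

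By homotopy lifting for complex Stiefel manifolds, we can deform $\Theta$ away from $A$ so that $\Theta|_{TE}=df$. Extend $f$ smoothly to a neighborhood of $A\cup E$, with $f=F$ near $A$ and $df=\Theta$ on $TX|_E$. Mergelyan's theorem for handles (\cite[Lemma 6.6]{F3}, \cite[Section 3.8]{F4}) gives holomorphic maps near $A\cup E$ which approximate $f$ uniformly near $A$, and together with the differential along $E$. These are compatible embeddings of $A\cup E$.

\emph{Passage to the limit.} We obtain regular values $a_j\uparrow\infty$ and embeddings $F_j$ of $\{\rho\leq a_j\}$, with $F_{j+1}$ as close to $F_j$ on $\{\rho\leq a_j\}$ as we wish. If the errors decrease fast enough, $F_j$ converges to a holomorphic map on $X$ which embeds every $\{\rho\leq a_{j-1}\}$.
\end{proof}

\section{The proof of Theorem \ref{main}}

Give the last coordinate the weight $m_N=m$. For $\zeta\in\C^N$ write $t\cdot\zeta=(t^{m_j}\zeta_j)_j$ and $\|\zeta\|^2=\sum|\zeta_j|^{2/m_j}$, so that $\|t\cdot\zeta\|=|t|\,\|\zeta\|$. We also put $\|z\|=\|(z,0)\|$. A \emph{cone} is a domain invariant under $\zeta\mapsto t\cdot\zeta$ for $t>0$.

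Let $\Omega$ be a pseudoconvex cone which contains no orbit $\C^*\cdot\zeta$; in particular $0\notin\Omega$. For $\zeta\in\Omega$ let $(\theta^-(\zeta),\theta^+(\zeta))$ be the component of $\{\theta\in\R:e^{i\theta}\cdot\zeta\in\Omega\}$ containing $0$. Its length is at most $2\pi$. The map $\lambda\mapsto e^\lambda\cdot\zeta$ is injective on the strip
\begin{equation}\label{strip}
\theta^-(\zeta)<\Im\lambda<\theta^+(\zeta),
\end{equation}
since otherwise $\Omega$ would contain the orbit. Its image is the \emph{leaf} through $\zeta$. Let $S$ be the space of leaves and $p:\Omega\to S$ the projection. The next statement is a version of the construction in \cite{BF}; for general real flows compare \cite{HI}.

\begin{proposition}\label{leaf}
The space $S$ is a Stein manifold of dimension $N-1$, the map $p$ is a holomorphic submersion, and $TS\oplus\C$ is holomorphically trivial. There is $v\in\Oo(\Omega)$ such that $v(e^\lambda\cdot\zeta)=v(\zeta)+\lambda$ whenever \eqref{strip} holds. In particular $(p,v):\Omega\to S\times\C$ is injective.
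\end{proposition}

\begin{proof}
The function $\theta^+$ is positive and lower semicontinuous. Let $\varphi$ be a closed analytic disc in $\Omega$, and let $h$ be a polynomial with $0<\Im h<\theta^+\circ\varphi$ on the unit circle. The discs $e^{th}\cdot\varphi$, $0\leq t\leq1$, have their boundaries in $\Omega$, so they lie in $\Omega$ by the continuity principle. Hence $\Im h(0)<\theta^+(\varphi(0))$. This shows that $-\theta^+$ is plurisubharmonic, and the same holds for $\theta^-$.

We claim:
\begin{itemize}
\item[$(*)$] if $U\subset\Omega$ is a ball and $e^\lambda\cdot U\subset\Omega$, then \eqref{strip} holds either for all $\zeta\in U$ or for none.
\end{itemize}
The set $U_0$ where it holds is open. Consider the plurisubharmonic functions $u_1=\theta^-$ and $u_2(\zeta)=\theta^-(e^\lambda\cdot\zeta)+\Im\lambda$. They agree on $U_0$. Elsewhere they are the left endpoints of disjoint intervals, whose lengths are locally bounded below by some $c>0$. So on a small ball the function $\min(|u_1-u_2|,c)\in W^{1,1}_{\rm loc}$ takes only the values $0$ and $c$, and it is constant almost everywhere. If this ball meets $U_0$, then $u_1=u_2$ almost everywhere on it, hence everywhere on it. Thus $U_0$ is closed in $U$, proving $(*)$.

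The map $p$ is open. To see that $S$ is Hausdorff, let $\zeta_k\to\zeta$ and $e^{\lambda_k}\cdot\zeta_k\to\zeta'$ in $\Omega$, where $(\zeta_k,\lambda_k)$ satisfies \eqref{strip}. We may assume $\lambda_k\to\lambda$. Then $(\zeta_k,\lambda)$ satisfies \eqref{strip} for large $k$, and by $(*)$ so does $(\zeta,\lambda)$. Hence $p(\zeta)=p(\zeta')$.

Given $\zeta\in\Omega$ with $\zeta_j\neq0$, let $T$ be a small ball around $\zeta$ in the hyperplane where the $j$-th coordinate equals $\zeta_j$. It is transverse to the orbits. Suppose that $t$ and $e^\lambda\cdot t$ lie in $T$ and that $(t,\lambda)$ satisfies \eqref{strip}. Then $e^\lambda$ is an $m_j$-th root of unity, and it fixes $\zeta$ if $T$ is small. By $(*)$ the pair $(\zeta,\lambda)$ satisfies \eqref{strip}, so $\lambda=0$. Thus $p|_T$ is injective. These maps form a holomorphic atlas of $S$ in which $p$ is a submersion.

Let $d(\zeta)=\inf\{\|\zeta'-\zeta\|:\zeta'\notin\Omega\}$. The continuous function $-\log d$ is plurisubharmonic on $\Omega$, because $d$ is the infimum over $\|\xi\|=1$ of the Hartogs radii at $t=0$ of the pseudoconvex sets $\{(\zeta,t):\zeta+t\cdot\xi\in\Omega\}$. Put
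\[
u(s)=\min_{p(\zeta)=s}\log\frac{\|\zeta\|}{d(\zeta)} .
\]
The sublevel set $\{u\leq c\}=p(\{\|\zeta\|=1,\ d\geq e^{-c}\})$ is compact. In a chart $T$,
\[
u(t)=\log\|t\|+\inf_{\theta^-(t)<\Im\lambda<\theta^+(t)}\bigl(\Re\lambda-\log d(e^\lambda\cdot t)\bigr).
\]
The expression in parentheses is independent of $\Re\lambda$, so the infimum is plurisubharmonic by Kiselman's minimum principle \cite{Ki}. The first term is strictly plurisubharmonic on $T$. Indeed, it is continuous, and off the coordinate hyperplanes it is a Fubini--Study potential in the variables $t_i^{1/m_i}$, $i\neq j$, whose derivatives are bounded away from zero. So $u$ is a continuous strictly plurisubharmonic exhaustion, and $S$ is Stein.

On $p^{-1}(p(T))$ define $v_T(e^\lambda\cdot t)=\lambda$, for $(t,\lambda)$ as in \eqref{strip}. The differences $v_T-v_{T'}$ are constant on leaves, and solving this Cousin problem on $S$ gives $v$. Finally, $\zeta\mapsto e^{-v(\zeta)}\cdot\zeta$ induces an immersion $S\to\C^N\setminus\{0\}$ transverse to the orbits. Its differential and the generator of the action trivialize $TS\oplus\C$.
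\end{proof}

\begin{proposition}\label{cone}
Let $\Omega$ be as above, and simply connected if $N=2$. Let $\Omega'\subset\Omega$ be a domain, and assume that a compact set $L\subset\Omega$ meets every leaf which meets $\Omega'$. Then $\Omega'$ is biholomorphic to a bounded domain of $\C^N$. Moreover, there are $\eps>0$ and $g\in\Oo(\Omega')$ such that $\Re g>0$ and $|g|$ is comparable to $\|\zeta\|^\eps$.
\end{proposition}

\begin{proof}
On each leaf, $\Re v-\log\|\zeta\|$ is constant and $\Im v$ varies by at most $2\pi$. Both functions are therefore bounded on $\Omega'$. For small $\eps$ we have $|\eps\Im v|<\pi/2$ on $\Omega'$. Then $g=e^{\eps v}$ has the stated properties and determines $v$.

There is an injective holomorphic immersion $F:S\to\C^N$. For $N\geq3$ this follows from Theorem \ref{emb} and Proposition \ref{leaf}. For $N=2$ the open Riemann surface $S$ is simply connected, because $p$ is a surjective submersion with connected fibers; so $S$ is the disc or the plane.

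The normal bundle of $F$ is $(\det TS)^{-1}$, which is trivial. As $S$ is Stein, there is a holomorphic map $\xi:S\to\C^N$ everywhere transverse to $F$. For small $r>0$ the map $(s,t)\mapsto F(s)+t\xi(s)$ is injective on the compact set $p(L)\times\{|t|\leq r\}$. Hence
\[
\zeta\longmapsto F(p(\zeta))+\frac{r}{1+g(\zeta)}\,\xi(p(\zeta))
\]
is bounded, holomorphic and injective on $\Omega'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $\rho=\Re w+P(z)$. The implications (1)$\Rightarrow$(2)$\Rightarrow$(5) and (4)$\Rightarrow$(3)$\Rightarrow$(2) are classical.

(5), (8) or (9) $\Rightarrow$ (6): if (6) fails, then $P(t\cdot z)=\Re(ct^m)$ for some $z\neq0$ and $c\in\C$. The polynomial curve $\gamma(t)=(t\cdot z,-1-ct^m)$ lies in $\{\rho=-1\}$, so (5) fails. A negative plurisubharmonic function is constant along $\gamma$, so (8) fails.

The distance from $\gamma(t)$ to $\de D$ is at least $c'(1+|t|)^{-k}$ for some $c',k>0$. By the mean value inequality, square integrable holomorphic functions restrict on $\gamma$ to polynomials of degree at most $kN$. If the Bergman metric exists, its pull-back by $\gamma$ is thus the pull-back of a Fubini--Study metric by a rational map. The divergent path $\gamma([0,\infty))$ then has finite length, and (9) fails.

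(6)$\Rightarrow$(7): the set of points of infinite type is closed and invariant under dilations. If it is not empty, it contains $0$, and the real analytic hypersurface $\de D$ contains a nonconstant holomorphic curve $(z(t),w(t))$ through $0$ (see \cite{DA} for both facts). Clearly $z(t)\not\equiv0$. After replacing $t$ by a power, we can write $z(t)=t^\mu\cdot(a+O(t))$ with $a\neq0$ and $\mu$ a positive integer. The harmonic functions $\eps^{-\mu m}P(z(\eps t))$ converge to $P(t^\mu\cdot a)$ as $\eps\downarrow0$. So $P(t\cdot a)$ is harmonic.

(7)$\Rightarrow$(1): take $b$ from Theorem \ref{bump} and set
\begin{equation}\label{cones}
\Omega=\{\rho<b(z)\},\qquad \Omega'=\{\rho<b(z)/2\}\supset D .
\end{equation}
Then $\Omega$ is a contractible pseudoconvex cone. It contains no orbit, because the subharmonic function $t\mapsto(\rho-b)(t\cdot\zeta)$ vanishes at $0$ and so cannot be negative on $\C^*$. For small $\delta>0$ the set
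\[
L=\{\|\zeta\|=1\}\cap\Bigl(\bigl(\overline{\Omega'}\cap\{\|z\|\geq\delta\}\bigr)\cup\{\|z\|\leq\delta,\ w\in(-\infty,0]\}\Bigr)
\]
is a compact subset of $\Omega$.

We check that $L$ meets the leaf through each $\zeta=(z,w)\in\Omega'$. We may assume $\|\zeta\|=1$ and $\|z\|<\delta$, so that $|w|\geq1/2$. The function $(P-b/2)(e^{i\theta}\cdot z)$ and its $\theta$-derivative are $O(\delta^m)$. In particular $\Re w\leq O(\delta^m)$. Rotate $\zeta$ by $e^{i\theta}$ so that $e^{im\theta}w$ moves to the negative real axis along the shorter arc. While $\Re(e^{im\theta}w)\geq-|w|/2$, the function $\rho-b/2$ decreases; afterwards it is negative because $\delta$ is small. So we reach $L$ without leaving $\Omega'$. By Proposition \ref{cone}, $\Omega'$ is biholomorphic to a bounded domain, and hence so is $D$.

(7)$\Rightarrow$(8), (9): with $g$ from Proposition \ref{cone}, the function $g_1(z,w)=g(z,w-1)$ is holomorphic near $\overline D$, has positive real part, and tends to infinity at infinity. So $-\Re(1/g_1)$ is a peak function and $-\log|g_1|$ is an antipeak function. The function $\max(\rho,-\Re(1/g_1))$ shows that the bounded realization of $D$ is hyperconvex. It is therefore Bergman complete by \cite{BP}, \cite{He}.

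(7)$\Rightarrow$(4): we know that $D$ is hyperbolic, and must show that a path $\sigma:[0,1)\to D$ of finite Kobayashi length converges in $D$. By the Schwarz lemma for $g_1$, there is $R$ such that every holomorphic disc in $D$ centered on $\sigma$ maps $\{|t|<1/2\}$ into $\{|\zeta|<R\}$. Let $\chi$ be a smooth convex function of exponential growth which vanishes on $(-\infty,R^2]$ and is positive elsewhere. Let $D_R$ be the component of $\{\rho+c\chi(|\zeta|^2)<0\}$ containing $\sigma$.

By Sard's theorem, $D_R$ is a smooth bounded pseudoconvex domain for a suitable $c>0$. It has finite type, since at each boundary point its defining function is either strictly plurisubharmonic or has the same Taylor series as $\rho$. Such domains are Kobayashi complete by Edigarian \cite[Theorem 1.1]{Ed}. Along $\sigma$ the Kobayashi metric of $D_R$ is at most twice that of $D$. So $\sigma$ converges in $D_R\subset D$.
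\end{proof}

\section{Applications}

Since we realized the larger cone $\Omega'$ as a bounded domain, homogeneity is only needed at infinity.

\begin{corollary}
Let $P$ define a model of finite type, and let $Q$ be a continuous real function with $Q(z)=o(\|z\|^m)$ as $z\to\infty$. Then every domain contained in $\{\Re w+P(z)+Q(z)<0\}$ is biholomorphic to a bounded domain. This holds in particular for the Kohn--Nirenberg domain \eqref{KN}, and for $\{\Re w+R(z)<0\}\subset\C^2$ whenever $R$ is a subharmonic polynomial which is not harmonic.
\end{corollary}

\begin{proof}
We have $Q\geq-b/2-C$ for some constant $C$, so the domain lies in a translate of the cone $\Omega'$ in \eqref{cones}. The domain \eqref{KN} lies in the model obtained by dropping $|zw|^2$. In the last case, absorb the harmonic terms of $R$ in $w$. The leading homogeneous part of what remains is subharmonic and not harmonic, so it satisfies (6).
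\end{proof}

Scaling methods identify many bounded domains with noncompact automorphism group with models. In the other direction, every h-extendible model occurs.

\begin{corollary}
For every model $D$ of finite type there are a bounded domain $D'$ biholomorphic to $D$ and a point $q\in\de D'$ such that the germ of $D'$ at $q$ is biholomorphic to the germ of $D$ at $0$, and an orbit of $\operatorname{Aut}(D')$ accumulates at $q$.
\end{corollary}

\begin{proof}
There is a bounded injective holomorphic map $\Psi$ on the neighborhood $\Omega'+(0,1)$ of $\overline D$. Take $D'=\Psi(D)$ and $q=\Psi(0)$, and conjugate the dilations by $\Psi$.
\end{proof}

We end with consequences of Theorem \ref{emb} alone.

\begin{corollary}
Let $X$ be a Stein manifold of dimension $n\geq2$.
\begin{enumerate}
\item $X$ admits an injective holomorphic immersion in $\C^{[3n/2]}$, and this dimension cannot be lowered in general.
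\item If $TX$ is trivial, for instance if $X$ is contractible or is a Riemann domain over $\C^n$, then $X$ admits an injective holomorphic immersion in $\C^{n+1}$. In this case every relatively compact domain in $X\times\C$ is biholomorphic to a bounded domain of $\C^{n+1}$.
\end{enumerate}
\end{corollary}

\begin{proof}
The manifold $X$ has the homotopy type of a complex of dimension at most $n$, and the space of complex $n$-frames in $\C^N$ is $2(N-n)$-connected. So the bundle map in Theorem \ref{emb} exists when $n\leq2(N-n)+1$, in particular for $N=[3n/2]$. Forster's examples \cite{Fs} have no holomorphic immersion in a smaller dimension.

In (2) the bundle map exists for $N=n+1$. The normal bundle of the resulting immersion $F$ is trivial, so there is a holomorphic transverse field $\xi$. For small $r>0$ the map $(x,t)\mapsto F(x)+rt\xi(x)$ is injective on a given compact subset of $X\times\C$.
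\end{proof}

Our method leaves out two cases of Theorem \ref{emb}. For $N=n$ the perturbation in Proposition \ref{hull} is not available. For $(n,N)=(1,2)$, the embedding problem for open Riemann surfaces, the fibers in Lemma \ref{push} are lines and Theorem \ref{AL}(2) fails.

\end{document}
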